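\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\ve{\varepsilon}
\def\RE{{\mathbb R}}
\def\CO{{\mathbb C}}
\def\TO{{\mathbb T}}
\def\EX{{\mathbb E}}
\def\PR{{\mathbb P}}
\def\K{{\mathcal K}}
\def\Y{{\mathcal Y}}
\def\R{{\mathcal R}}
\def\M{{\mathcal M}}
\def\Q{{\mathcal Q}}
\def\ft{{\mathfrak t}}
\def\fs{{\mathfrak s}}
\def\fc{{\mathfrak c}}
\def\fd{{\mathfrak d}}
\def\fn{{\mathfrak n}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Var}{Var}
\newcommand{\av}[1]{\left\langle #1\right\rangle_{\theta}}

\title[Body resonances and slow transport]{Body resonances and slow transport of classical waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the wave equation in $\RE^3$ with a Poisson cloud, of density $\rho$, of bodies of arbitrary shape, size $\ve$ and contrast $\ve^{-2}$, driven at the frequency of a body resonance. The lifetime $1/\ve$ of the resonance may be comparable to the mean free time $1/\rho$, or as long as any fixed power of it. We prove that, with probability tending to one, the wave obeys a radiative transfer equation with memory, with a polynomial error and for a polynomially large number of lifetimes. After many lifetimes the energy diffuses, with constant $l^2/(3(l+t_*))$, where $l$ is the mean free path and $t_*$ is the lifetime. This derives from the wave equation the resonant reduction of the transport velocity predicted by van Albada, van Tiggelen, Lagendijk and Tip, including the regime of radiation trapping, where that velocity tends to zero.
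\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\RE^3$ be a non-empty bounded open set and let $\Y=\{y_j\}$ be a Poisson process of intensity $\rho$ in $\RE^3$. This paper deals with the random operator
\[
H(\ve,\rho):=-b\,\Delta\,,\qquad b:=\ve^2\,1_{\mathcal O}+1_{\RE^3\setminus\mathcal O}\,,\qquad
\mathcal O:=\bigcup_j\,(y_j+\ve\Omega)\,,
\]
which is self-adjoint in $L^2(\RE^3;b^{-1}dx)$ on the domain $H^2(\RE^3)$, and with the wave equation
\begin{equation}\label{WE}
b^{-1}\partial_t^2u-\Delta u=\mathsf F\,,\qquad u=0\ \text{ for }t\le0\,.
\end{equation}
The parameters $\ve$ and $\rho$ are both small. The wave speed is $\ve$ in the bodies and $1$ outside, and there is no absorption.

The operator with a single body was analysed by Mantile and Posilicano in \cite{MP2}. They located its resonances near the reciprocals of the eigenvalues of the Newton potential operator
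\[
N_0:L^2(\Omega)\to L^2(\Omega)\,,\qquad N_0h(x):=\frac1{4\pi}\int_\Omega\frac{h(x')\,dx'}{|x-x'|}\,,
\]
and computed the widths to first order in $\ve$; time-harmonic formulae of this kind appear in \cite{ADFMS}. They also raised the question of how these resonances act on the time evolution. The widths are felt only at times of order $1/\ve$, whereas the point scatterer approximation of \cite{MP1} stops short of the time $\ve^{-1/11}$.

This question matters most when there are many bodies. At resonance, each of them scatters like an obstacle as large as the wavelength, and it holds the energy for a long time before emitting it. In 1991 van Albada, van Tiggelen, Lagendijk and Tip \cite{vA} argued that energy then travels through the medium much more slowly than the phase does, and so explained the small diffusion constants they had measured. Their theory, reviewed in \cite{LvT}, is the standard description of resonant multiple scattering; in cold atomic clouds the observed reduction of the velocity exceeds four orders of magnitude \cite{Lab}. It rests on the ladder approximation, which goes back to Foldy \cite{Fol}, and to our knowledge it has not been proved for any wave equation. Our purpose is to prove it for \eqref{WE}. The width computed in \cite{MP2} turns out to be the rate in the memory kernel of the transport equation.

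\subsection{Notation}\hfill

\noindent$\bullet$ $\|\cdot\|$ is an $L^2$ norm, an $\ell^2$ norm or the corresponding operator norm, and $\|\cdot\|_p$ is the $L^p$ norm. The scalar product $\langle\cdot,\cdot\rangle$ is antilinear in its first argument.

\noindent$\bullet$ $\av{\cdot}$ is the average over $\theta\in{\mathbb S}^2$, normalized by $\av1=1$.

\noindent$\bullet$ $\hat v(\xi)=\int e^{-i\xi\cdot x}v(x)\,dx$ and $D=-i\nabla$. A Fourier multiplier and its convolution kernel are denoted by the same letter.

\noindent$\bullet$ $\tilde f(z)=\int e^{izT}f(T)\,dT$ is the Fourier--Laplace transform in time.

\noindent$\bullet$ $\delta_y$ is the Dirac mass at $y$, and $B(y,r)$ is the open ball of center $y$ and radius $r$.

\noindent$\bullet$ $C$ and $c$ are positive constants which do not depend on $\ve$, $\rho$ or $\Y$. A quantity is $O(\rho^\infty)$ if it is $O(\rho^n)$ for every $n$. The symbol $\prec$ is defined after Lemma \ref{sampling}.

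\subsection{Results}\hfill

Fix an eigenvalue $\lambda_\circ>0$ of $N_0$, of any multiplicity, whose eigenprojection $\Pi$ satisfies $\Pi1\ne0$. The largest eigenvalue always qualifies, because it has a positive eigenfunction. Put
\begin{equation}\label{param}
\kappa:=\lambda_\circ^{-1/2}\,,\qquad \gamma:=\frac{\kappa^4\|\Pi1\|^2}{8\pi}\,,\qquad \tau:=\frac1{2\gamma}\,,\qquad\beta:=\frac{2\pi}{\kappa^2}\,.
\end{equation}
The expansion in \cite[Theorem 1.1]{MP2}, for the eigenvector $\Pi1/\|\Pi1\|$, reads $(\kappa-i\ve\gamma)^2+O(\ve^2)$. Thus $\tau/\ve$ is the lifetime of the energy stored in one body. We fix $M\ge1$ and assume that
\begin{equation}\label{regime}
\rho^M\le\ve\le M\rho\,,\qquad \mu:=\ve/\rho\,.
\end{equation}
The number $\mu$ measures the ratio of the time of flight between two collisions to the lifetime. The medium is excited by a localized source whose bandwidth is of the order of the resonance width:
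\[
\mathsf F(t,x):=\ve^{1/2}f(\ve t)\,e^{-i\kappa t}\phi(x)\,,\qquad f\in C_c^\infty((0,\infty))\,,\quad\phi\in C_c^\infty(\RE^3)\,.
\]
The radiation pattern of the source and the energy density of the wave are
\[
S(\theta):=\frac{\kappa^2}{4\pi}\,|\hat\phi(\kappa\theta)|^2\,,\qquad E(t,x):=\tfrac12\big(b^{-1}|\partial_tu|^2+|\nabla u|^2\big)\,.
\]

The macroscopic variables are $T=\ve t$ and $X=\rho x$. A body keeps the phase of the wave for a macroscopic time, so the limit equation involves a correlation $W(T_1,T_2,X,\theta)$ at two times. Let $\M_1$ and $\M_2$ denote the operator
\[
\M g(T):=\gamma\int_0^\infty e^{-\gamma T'}g(T-T')\,dT'
\]
acting on $T_1$ and on $T_2$ respectively. The \emph{radiative transfer equation with memory} is
\begin{equation}\label{RTE}
\begin{split}
\big(\mu(\partial_{T_1}+\partial_{T_2})+\theta\cdot\nabla_X\big)W={}&2\beta\M_1\M_2\av W-\beta(\M_1+\M_2)W\\
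&+f(T_1)\overline{f(T_2)}\,S(\theta)\,\delta_0(X)\,,
\end{split}
\end{equation}
with $W=0$ when $\min\{T_1,T_2\}\le0$. It is a time-domain form of the transport equation of the physical literature (see \cite{LvT} and \cite[Appendix A]{Pie}). We write $\widehat W(T_1,T_2,P,\theta)$ for the Fourier transform in $X$ of its solution, which is given by \eqref{What} below.

\begin{theorem}\label{main}
There is $\delta>0$, depending only on $M$, with the following property. Let $a\in C_c^\infty(\RE^3)$ or $a=1$. Let $\rho$ be small enough, assume \eqref{regime}, and let $|P|\le\rho^{-\delta}$. Then, with probability at least $1-C\rho^{1/12}$, the solution of \eqref{WE} satisfies, for all $T,T_1,T_2\in[0,\rho^{-\delta}]$,
\begin{equation}\label{main1}
\begin{split}
\Big|\,\frac{\kappa^2}{\mu}\,e^{i\kappa(T_1-T_2)/\ve}\big\langle u(T_2/\ve),\,&e^{-i\rho P\cdot x}a(D)u(T_1/\ve)\big\rangle\\
&-\av{a(\kappa\theta)\widehat W(T_1,T_2,P,\theta)}\Big|\le\rho^{1/12}
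\end{split}
\end{equation}
and
\begin{equation}\label{main2}
\Big|\int e^{-i\rho P\cdot x}E(T/\ve,x)\,dx-\mathcal E(T,P)\Big|\le\rho^{1/12}\,,
\end{equation}
where
\begin{equation}\label{Ekin}
\mathcal E(T,P):=\av{\big((\mu+2\beta\tau\M_1\M_2)\widehat W\big)(T,T,P,\theta)}.
\end{equation}
The constant $C$ and the threshold for $\rho$ depend only on $M,\Omega,\lambda_\circ,f,\phi,a$.
\end{theorem}

These estimates concern a single realization of the medium and involve no time average. By \eqref{main1} with $a=1$, the first term in \eqref{Ekin} describes $\kappa^2|u|^2$, the energy in flight. The second is the energy stored in the bodies and in their near fields. When $\mu\to0$ only the stored energy survives: this is radiation trapping.

At the frequency $\kappa+\ve\nu$ the mean free path is $\ell(\nu)/\rho$, where
\[
\ell(\nu):=\frac{\kappa^2}{4\pi}\Big(1+\frac{\nu^2}{\gamma^2}\Big)\,.
\]

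\begin{theorem}\label{diff}
Let $\rho\to0$ under \eqref{regime}, with $\mu\to\mu_0\in[0,M]$, and let $T\to\infty$ with $T\le\rho^{-\delta}$. Then, for every bounded continuous $\Phi$, in probability,
\[
\int\Phi\Big(\frac{\rho x}{\sqrt T}\Big)E\Big(\frac T\ve,x\Big)dx\ \longrightarrow\
\frac{\av S}{2\pi}\int_\RE|\tilde f(\nu)|^2\int_{\RE^3}\Phi(X)\,\frac{e^{-|X|^2/(4\mathsf D(\nu))}}{(4\pi\mathsf D(\nu))^{3/2}}\,dX\,d\nu\,,
\]
where
\[
\mathsf D(\nu):=\frac{\ell(\nu)^2}{3\,(\mu_0\ell(\nu)+\tau)}\,.
\]
\end{theorem}

In the original variables, with $l=\ell(\nu)/\rho$ and $t_*=\tau/\ve$, the diffusion constant is
\[
\tfrac13\,v_E\,l\,,\qquad v_E=\frac l{l+t_*}\,,\qquad t_*=\frac{4\pi\lambda_\circ^2}{\ve\,\|\Pi1\|^2}\,.
\]
This is the law predicted in \cite{vA,LvT}. The usual linear Boltzmann equation, with the exact cross section of one body, would give $l/3$; it therefore fails throughout the range \eqref{regime}. The shape of the bodies enters only through $\lambda_\circ$ and $\|\Pi1\|$. We have not tried to optimize the exponents $\delta$ and $1/12$.

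Rigorous kinetic limits have been obtained for other media. For the Schr\"odinger equation, the linear Boltzmann equation was derived at weak coupling in \cite{EY} and at low density in \cite{EE}, and diffusion at weak coupling was proved in \cite{ESY} and, in a time-averaged form on the lattice, in \cite{BDH}. Lattice waves with weak mass disorder are treated in \cite{LS}. In these works collisions are instantaneous on the kinetic time scale. For subwavelength resonators, the closest results we know concern one bubble over long times \cite{LiS}, the Foldy--Lax approximation for clusters \cite{MS2}, and effective media \cite{AZ,MS1}. An effective medium describes the coherent wave, which here loses its energy after a few collisions.

Our plan is that of Black, Drogin and Hern\'andez \cite{BDH} for the Anderson model, which builds on \cite{EKYY}: bound the fluctuations of the resolvent by means of an $L^4$ estimate, find a self-consistent equation for its mean, and then find one for products of two resolvents. Their estimate rests on the smallness of a Gaussian potential. Here each body scatters as strongly as energy conservation allows a point scatterer to do, and we work at a distance from the real axis which can be smaller than the collision rate by any fixed power of $\rho$. We use the resonance itself. At the frequency $\kappa+\ve z$, $\im z>0$, a body absorbs a definite fraction of the wave that reaches it, and this bounds the field at the points $y_j$. A two-sided sampling inequality, proved by matrix concentration in the spirit of \cite{BG}, then bounds the field everywhere (Lemma \ref{apriori}). A further estimate shows that the wave cannot concentrate where recurrent scattering is strong (Lemma \ref{strong}). No multiple scattering series is summed.

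\section{The model operator and its resolvent}\label{S2}

Until Subsection \ref{S41} we work on the torus $\TO:=\RE^3/L{\mathbb Z}^3$, $L:=\ve^{-3}$, with frequencies $\xi\in\TO^*:=(2\pi/L){\mathbb Z}^3$. Now $\Y$ is a Poisson process of intensity $\rho$ on $\TO$, and $|x|$ is the distance from $x$ to $0$. We put
\[
K:=\rho^{-\delta}\,,\qquad \mathcal D:=\{z\in\CO:|z|\le K,\ \im z\ge1/K\}\,,\qquad k:=\kappa+\ve z\,.
\]
All estimates are uniform in $z\in\mathcal D$. By \eqref{regime}, $|\log\ve|\le CK$, and a quantity which is $O(\rho^\infty)$ remains so after multiplication by a power of $1/\ve$.

Let $\K$ be the space of trigonometric polynomials with frequencies $|\xi|\le3\kappa$. For $v\in\K$ and a finite complex measure $\psi$ (functions are regarded as measures), set
\[
\|v\|_\K^2:=\frac1{L^3}\sum_{|\xi|\le3\kappa}\big(\rho+\big||\xi|-\kappa\big|\big)|\hat v(\xi)|^2\,,\qquad
\|\psi\|_{\K'}^2:=\frac1{L^3}\sum_{|\xi|\le3\kappa}\frac{|\hat\psi(\xi)|^2}{\rho+||\xi|-\kappa|}\,.
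\]
Then $\|\psi\|_{\K'}$ is the norm of the functional $v\mapsto\int v\,d\psi$ on $\K$.

\begin{lemma}\label{norms}
For $v\in\K$,
\begin{align*}
\|v\|_p&\le C\|v\|\le C\rho^{-1/2}\|v\|_\K\,,&&2\le p\le\infty\,,\\
\|v\|_p&\le C|\log\rho|^{1/2}\|v\|_\K\,,&&4\le p\le\infty\,.
\end{align*}
Moreover $\|\delta_y\|_{\K'}+\|\phi\|_{\K'}\le C|\log\rho|^{1/2}$, and $\|\psi\|_{\K'}\le\rho^{-1/2}\|\psi\|$ for $\psi\in L^2(\TO)$.
\end{lemma}

\begin{proof}
Suppose that $v$ has its frequencies in the shell $||\xi|-\kappa|\le r$, where $1/L\le r\le2\kappa$. The shell contains at most $CrL^3$ points of $\TO^*$, so $\|v\|_\infty\le Cr^{1/2}\|v\|$. With $r=2\kappa$ this gives the first line.

We claim that also $\|v\|_4\le Cr^{1/2}\|v\|$. This is clear if $r\ge\kappa/4$. Otherwise, take a Schwartz function $\vartheta$ with $|\vartheta|\ge1$ on $[-\frac12,\frac12]^3$ and $\hat\vartheta$ supported in the unit ball. The function $\vartheta(x/L)v(x)$ has norm at most $C\|v\|$ in $L^2(\RE^3)$, and its Fourier transform is supported in $||\xi|-\kappa|\le2r$. Write it in polar frequency coordinates and apply on each sphere the Stein--Tomas inequality $\|\widehat{h\,d\sigma}\|_{L^4(\RE^3)}\le C\|h\|_{L^2({\mathbb S}^2)}$ (see \cite[Chapter IX]{St}). The Cauchy--Schwarz inequality in the radius gives the claim.

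The second line follows by splitting $v$ into $O(|\log\rho|)$ dyadic shells, the thinnest with $r=\rho$, and interpolating. The remaining bounds follow by duality.
\end{proof}

Let $\K_0\subset\K$ consist of the polynomials with frequencies in $||\xi|-\kappa|\le\rho/K$.

\begin{lemma}\label{sampling}
Let $\mathcal G$ be the event that
\begin{align}
\sum_j|v(y_j)|^2&\le K\|v\|_\K^2&&\text{for all }v\in\K\,,\label{upper}\\
\sum_j|v(y_j)|^2&\ge\tfrac14\,\rho\,\|v\|^2&&\text{for all }v\in\K_0\,.\label{lower}
\end{align}
Then $\PR(\mathcal G^c)=O(\rho^\infty)$.
\end{lemma}

\begin{proof}
We use the matrix Chernoff inequalities \cite[Theorem 1.1]{Tr}. Let $Z$ be a sum of independent non-negative $d\times d$ matrices of norm at most $B$, and let $\lambda_-$, $\lambda_+$ be the extreme eigenvalues of $\EX Z$. Then
\[
\PR(\|Z\|\ge x)\le d\,2^{-x/B}\quad(x\ge2e\lambda_+)\,,\qquad
\PR\big(\lambda_{\min}(Z)\le\lambda_-/2\big)\le d\,e^{-\lambda_-/(8B)}\,.
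\]
Outside an event of probability $O(\rho^\infty)$ we have $\frac12\rho L^3\le\#\Y\le2\rho L^3$. Given $\#\Y$, the points are independent and uniform, and the quadratic form $\sum_j|v(y_j)|^2$ has mean $\#\Y\,L^{-3}\|v\|^2$. On $(\K,\|\cdot\|_\K)$ we have $\lambda_+\le2$ and $B\le C|\log\rho|$. On $(\K_0,\|\cdot\|)$ we have $\lambda_-\ge\rho/2$ and $B\le C\rho/K$. In both cases $d\le CL^3$. Hence the two inequalities fail with conditional probability at most $CL^3e^{-cK/|\log\rho|}$.
\end{proof}

Put $\Lambda:=K$ on $\mathcal G$ and $\Lambda:=(1+\#\Y)/\ve$ on $\mathcal G^c$. We write
\[
A\prec B\,,\quad\text{or}\quad A=O_\prec(B)\,,\qquad\text{if }|A|\le C\Lambda^nB\text{ for every configuration,}
\]
with an exponent $n$ which may depend on $M$ but \emph{not on} $\delta$. The constant $C$ may depend on $\delta$. For deterministic quantities this means $|A|\le CK^nB$. Every random variable below is bounded by a fixed power of $(1+\#\Y)/\ve$, so that $\mathcal G^c$ contributes $O(\rho^\infty)$ to its expectation. Therefore
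\begin{equation}\label{rule}
A\prec B\quad\Longrightarrow\quad\EX|A|\prec\EX B+O(\rho^\infty)\,.
\end{equation}
The same holds for expectations conditioned on an event of probability at least $\frac12$. We shall need finitely many inequalities of the form $CK^n\rho^c\le\frac12$, with $c$ independent of $\delta$. They hold if first $\delta$, and then $\rho$, is small enough, and we assume this from now on.

Define $J_y:L^2(\TO)\to L^2(\Omega)$ by $J_yv(x):=v(y+\ve x)$, and put $J_j:=J_{y_j}$ and $Jv:=(J_jv)_j$. Then
\begin{equation}\label{Jid}
J_y^*J_y=\ve^{-3}\,1_{y+\ve\Omega}\,,\qquad\int_\TO\|J_yv\|^2dy=|\Omega|\,\|v\|^2\,.
\end{equation}

\begin{lemma}\label{traces}
For $v\in\K$ and $\varphi\in H^{3/2}(\TO)$,
\[
\sum_j|v(y_j)|^2\prec\|v\|_\K^2\,,\qquad\sum_j\|J_jv-v(y_j)\|^2\prec\ve^2\|v\|_\K^2\,,\qquad\|J\varphi\|\prec\|\varphi\|_{H^{3/2}}\,.
\]
Dually, for numbers $q=(q_j)$ and functions $h=(h_j)$ in $L^2(\Omega)$,
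\begin{gather*}
\Big\|\sum_jq_j\delta_{y_j}\Big\|_{\K'}\prec\|q\|\,,\qquad
\Big\|J^*h-\sum_j\Big(\int_\Omega h_j\Big)\delta_{y_j}\Big\|_{\K'}\prec\ve\|h\|\,,\\
\|J^*h\|_{H^{-3/2}}\prec\|h\|\,.
\end{gather*}
\end{lemma}

\begin{proof}
The first bound is \eqref{upper} on $\mathcal G$, and follows from Lemma \ref{norms} on $\mathcal G^c$. For the second, apply the first to $v(\cdot+\ve x)-v$, whose norm is at most $C\ve\|v\|_\K$, and integrate over $x\in\Omega$.

The polynomial $L^{-3}\sum_{|\xi|\le\min\{1,\kappa\}}e^{i\xi\cdot(x-x_0)}$ has bounded norm in $\K$ and real part at least $c$ on $B(x_0,1)$. By the first bound, every unit ball contains $O_\prec(1)$ points of $\Y$. For every finite $p\ge2$, the H\"older and Sobolev inequalities give
\[
\|J_j\varphi\|\le C\ve^{-3/p}\|\varphi\|_{L^p(B(y_j,1))}\le C_p\,\ve^{-3/p}\|\varphi\|_{H^{3/2}(B(y_j,1))}\,.
\]
Take $p=3M/\delta$, so that $\ve^{-3/p}\le K$, and sum the squares.
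\end{proof}

Let $R_0:=(-\Delta-k^2)^{-1}$. Since $L\im k\ge\ve^{-2}/K$, the method of images gives
\begin{equation}\label{images}
R_0(x)=\frac{e^{ik|x|}}{4\pi|x|}+O(\rho^\infty)\,.
\end{equation}
Fix a smooth radial $\chi:\RE^3\to[0,1]$, equal to $1$ for $|\xi|\le2\kappa$ and to $0$ for $|\xi|\ge3\kappa$, and put
\[
G:=\chi(D)R_0\,,\qquad\Gamma:=R_0-G\,.
\]
The multiplier of $\Gamma$ is a symbol of order $-2$, uniformly in $k$. Hence $\Gamma$ is bounded from $H^{-3/2}$ to $H^{1/2}$, and
\begin{equation}\label{kernels}
|\Gamma(x)|\le C|x|^{-1}(1+|x|)^{-4}\,,\qquad|G(x)|\le C|x|^{-1}\,.
\end{equation}
From $||\xi|-k|\ge\max\{\ve/K,\,||\xi|-\kappa|-\ve K\}$ we obtain
\begin{equation}\label{symbol}
\big||\xi|^2-k^2\big|\ge cK^{-2}\big(\ve+\big||\xi|-\kappa\big|\big)\,,\qquad\|G\|_\infty+\|\nabla G\|_\infty\prec1\,.
\end{equation}
Since $\im(|\xi|^2-k^2)^{-1}\prec\ve|\xi|^{-4}$ for $|\xi|\ge2\kappa$, formula \eqref{images} also gives
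\begin{equation}\label{ImG}
\im G(0)=\frac\kappa{4\pi}+O_\prec(\ve)\,.
\end{equation}

On the torus it is convenient to let the contrasts of overlapping bodies add up. Thus we replace $b^{-1}$ by $1+V$, where $V:=(\ve^{-2}-1)\sum_j1_{y_j+\ve\Omega}$. By \eqref{Jid}, the stationary problem is solved by
\[
R:=\big(-\Delta-k^2(1+V)\big)^{-1}=(-\Delta-k^2-\alpha J^*J)^{-1}\,,\qquad\alpha:=\ve(1-\ve^2)k^2\,.
\]
Multiplying the equation for $R\psi$ by $\overline{kR\psi}$, integrating and taking imaginary parts, one finds
\begin{equation}\label{trivial}
\|\nabla R\psi\|+|k|\,\|R\psi\|\le2\,\|\psi\|/\im k
\end{equation}
for every $k$ in the upper half-plane. For $z\in\mathcal D$, multiplication by $\overline{R\psi}$ gives
\begin{equation}\label{passive}
\im\langle\psi,R\psi\rangle\ge-\im(\alpha^{-1})\,\|\alpha JR\psi\|^2\,,\qquad-\im(\alpha^{-1})\ge c/K\,.
\end{equation}

The response of one body is described by the coefficients
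\[
m(z):=\frac\gamma{\gamma-iz}\,,\qquad\ft:=\frac{4\pi i}\kappa\,m(z)\,,\qquad\Theta:=\ft^{-1}+G(0)\,.
\]
We have $|m|\le1$, $\re m=|m|^2(1+\im z/\gamma)$ and $\ft^{-1}=-\frac{\kappa}{4\pi}(i+z/\gamma)$. By \eqref{symbol} and \eqref{ImG},
\begin{equation}\label{Theta}
\im\Theta\le-c/K\,,\qquad\Theta\prec1\,,\qquad\im\ft\ge cK^{-2}\,.
\end{equation}

\begin{lemma}\label{body}
There is $\omega\in L^2(\Omega)$ such that $\|\omega\|\le C$, $\int_\Omega\omega=1+O_\prec(\ve)$, and
\[
\big\|(\alpha^{-1}-J_yR_0J_y^*)\,\omega-\ft^{-1}\big\|\prec\ve\,.
\]
\end{lemma}

\begin{proof}
The operator $J_yR_0J_y^*$ has kernel $R_0(\ve(x-x'))$. By \eqref{images}, in operator norm,
\[
\alpha^{-1}-J_yR_0J_y^*=\frac{\lambda_\circ-N_0}\ve-\frac{2z}{\kappa^3}-\frac{i\kappa}{4\pi}\,\langle1,\cdot\rangle1+O_\prec(\ve)\,.
\]
The function $\Pi1-1$ is orthogonal to $\ker(\lambda_\circ-N_0)$. So there is $\omega_1$ with $\|\omega_1\|\le C|z|$ and
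$(\lambda_\circ-N_0)\omega_1=2z\kappa^{-3}\|\Pi1\|^{-2}(\Pi1-1)$. Take $\omega:=\|\Pi1\|^{-2}\Pi1+\ve\omega_1$. Up to $O_\prec(\ve)$, its image is the constant $-2z\kappa^{-3}\|\Pi1\|^{-2}-i\kappa/(4\pi)$, which equals $\ft^{-1}$ by \eqref{param}.
\end{proof}

\subsection{The Foldy--Lax system}\hfill

Given a measure $\psi$, we look for a field $v\in\K$ and charges $q=(q_j)$ such that
\begin{equation}\label{FL}
v=G\Big(\psi+\sum_jq_j\delta_{y_j}\Big)\,,\qquad\Theta\,q_j=v(y_j)\,.
\end{equation}

\begin{lemma}\label{apriori}
The system \eqref{FL} has a unique solution $v=:\R\psi$, and
\begin{equation}\label{key}
\|\R\psi\|_\K\prec\|\psi\|_{\K'}\,.
\end{equation}
The kernel $\R(x,y):=\R\delta_y(x)$ is symmetric and $\im\R(y,y)\ge0$. The number $\ft_y:=(\Theta-\R(y,y))^{-1}$ satisfies
\begin{equation}\label{ty}
|\ft_y|\le CK\,,\qquad0<1/\im\ft_y\prec1\,,\qquad\ft_y-\ft=\ft\,\ft_y\big(\R(y,y)-G(0)\big)\,.
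\end{equation}
If a point $y$ is added to $\Y$, its charge is $\ft_yv(y)$ and the field becomes
\begin{equation}\label{add}
v+\ft_y\,v(y)\,\R(\cdot,y)\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $(v,q)$ be a solution and put $\psi':=\psi+\sum_jq_j\delta_{y_j}$. The multiplier of $G$ has non-negative imaginary part, so
\[
0\le\im\int v\,d\overline{\psi'}=\im\int v\,d\bar\psi+\im\Theta\,\|q\|^2\,.
\]
By \eqref{Theta},
\begin{equation}\label{absorb}
\frac cK\,\|q\|^2\le\im\int v\,d\bar\psi\le\|\psi\|_{\K'}\|v\|_\K\,.
\end{equation}
This gives uniqueness, hence existence, as the system is finite-dimensional. It also gives $\im\R(y,y)\ge0$. The symmetry of the kernel follows from $G(-x)=G(x)$.

We claim that
\begin{equation}\label{obs}
\|v\|_\K^2\prec\|\psi'\|_{\K'}^2+\sum_j|v(y_j)|^2\,.
\end{equation}
On $\mathcal G^c$ this follows from \eqref{symbol}, because $1/\ve\le\Lambda$. On $\mathcal G$, write $v=v'+v''$, where $v'$ is the orthogonal projection of $v$ on $\K_0$. The frequencies of $v''$ satisfy $||\xi|-\kappa|>\rho/K$, so \eqref{symbol} gives $\|v''\|_\K\le CK^3\|\psi'\|_{\K'}$. By \eqref{lower} and \eqref{upper},
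\[
\|v'\|_\K^2\le2\rho\|v'\|^2\le8\sum_j|v'(y_j)|^2\le16\sum_j|v(y_j)|^2+16K\|v''\|_\K^2\,,
\]
which proves \eqref{obs}. By Lemma \ref{traces} and $v(y_j)=\Theta q_j$, the right side of \eqref{obs} is $\prec\|\psi\|_{\K'}^2+\|q\|^2$. With \eqref{absorb} we get $\|v\|_\K^2\prec\|\psi\|_{\K'}^2+\|\psi\|_{\K'}\|v\|_\K$, and \eqref{key} follows.

In particular $\R(y,y)\prec1$, so $\ft_y^{-1}\prec1$, while $\im\ft_y^{-1}\le-c/K$. This proves the two bounds in \eqref{ty}; the identity follows from the definition of $\Theta$. Finally, if the added point has charge $q_y$, the new field is $\R(\psi+q_y\delta_y)$. Its value at $y$ must be $\Theta q_y$, whence $q_y=\ft_yv(y)$.
\end{proof}

We recall the Mecke formula \cite[Theorem 4.4]{LP2}. For a non-negative or integrable function $F$ of $n$ points and of the configuration,
\begin{equation}\label{Mecke}
\EX\sum_{\substack{x_1,\dots,x_n\in\Y\\ \text{distinct}}}F(x_1,\dots,x_n;\Y)=\rho^n\int_{\TO^n}\EX\,F\big(x_1,\dots,x_n;\Y\cup\{x_1,\dots,x_n\}\big)\,dx\,.
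\end{equation}
We now compare the true field $u_z:=R\phi$ with $v_z:=\R\phi$. Note that $\|v_z\|_{H^{1/2}}\prec\rho^{-1/2}$.

\begin{theorem}\label{reduction}
One has
\[
\EX\|u_z-v_z\|_{H^{1/2}}^2\prec1\,,\qquad\EX\big|\langle\phi,u_z-v_z-\Gamma\phi\rangle\big|\prec\rho^{1/2}\,.
\]
\end{theorem}

\begin{proof}
We drop the index $z$ and put $h:=\alpha Ju$, $U:=\chi(D)u$ and $Z:=\|U-v\|_\K$. Then
\begin{equation}\label{split}
U=G(\phi+J^*h)\,,\qquad u-U=\Gamma(\phi+J^*h)\,.
\end{equation}
We have $\|U\|_\K\prec1+Z$, and Lemma \ref{traces} gives $\|u-U\|_{H^{1/2}}\prec1+\|h\|$. By \eqref{passive}, $\|h\|^2\le CK|\langle\phi,u\rangle|\prec1+Z+\|h\|$. Hence
\begin{equation}\label{Zb}
\|h\|+\|u-U\|_{H^{1/2}}\prec1+Z\,,\qquad\|u\|\prec\rho^{-1/2}(1+Z)\,.
\end{equation}

On the $j$-th body, \eqref{split} reads
\begin{equation}\label{jth}
(\alpha^{-1}-J_jR_0J_j^*)h_j+J_jGJ_j^*h_j=J_jU+J_j\Gamma\phi+\sum_{l\ne j}J_j\Gamma J_l^*h_l\,.
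\end{equation}
Let $\eta(x):=(\ve+|x|)^{-1}(1+|x|)^{-4}$. Then $\|J_j\Gamma J_l^*\|\le C\eta(y_j-y_l)$. Indeed, by \eqref{kernels} the kernel satisfies this bound pointwise when $|y_j-y_l|\ge2\ve\operatorname{diam}\Omega$, and otherwise its Hilbert--Schmidt norm is at most $C/\ve$. Put
\[
\mathcal N^2:=\|J\Gamma\phi\|^2+\sum_j\Big(\sum_{l\ne j}\eta(y_j-y_l)\|h_l\|\Big)^2\,,\qquad Q_j:=\int_\Omega h_j\,.
\]
Multiply \eqref{jth} by $\omega$, without conjugation, and integrate over $\Omega$. The kernel of $J_jR_0J_j^*$ is symmetric, so by Lemma \ref{body} and \eqref{symbol} the left side gives $(\ft^{-1}+G(0))Q_j+O_\prec(\ve\|h_j\|)$. Using Lemma \ref{traces} for $J_jU$, we obtain
\[
\Theta\,Q_j=U(y_j)+d_j\,,\qquad\|d\|\prec\ve(1+Z)+\mathcal N\,.
\]
Together with \eqref{split}, this says that $U=\R(\phi+\psi)$, where
\[
\psi:=J^*h-\sum_jQ_j\delta_{y_j}+\Theta^{-1}\sum_jd_j\delta_{y_j}\,.
\]
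By \eqref{key} and Lemma \ref{traces},
\begin{equation}\label{ZN}
Z\prec\ve(1+Z)+\mathcal N\,.
\end{equation}

It remains to bound $\mathcal N$. Add bodies at the points $x_1,\dots,x_n$ and put $J':=(J_{x_i})_i$. If $h'$ denotes the densities on the new bodies, the new field is $u+RJ'^*h'$, so that $(\alpha^{-1}-J'RJ'^*)h'=J'u$. By \eqref{passive}, $\|h'\|\le CK\|J'u\|$. Now expand the square in $\mathcal N^2$ and use \eqref{Mecke} with $n=1,2,3$, and \eqref{Jid}:
\[
\EX\mathcal N^2\le C\rho+CK^2\big(\rho^2\|\eta\|_2^2+\rho^3\|\eta\|_1^2\big)\,\EX\|u\|^2\prec\rho\,(1+\EX Z^2)\,.
\]
In the last step we used \eqref{Zb} and $\|\eta\|_1+\|\eta\|_2\le C$. By \eqref{ZN}, $\EX Z^2\prec\rho(1+\EX Z^2)$. Since $\EX Z^2$ is finite by \eqref{trivial}, we conclude that $\EX Z^2\prec\rho$.

The first assertion follows from \eqref{Zb} and $\|U-v\|_{H^{1/2}}\le C\rho^{-1/2}Z$. For the second, write
\[
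\langle\phi,u-v-\Gamma\phi\rangle=\langle\phi,U-v\rangle+\langle J\Gamma^*\phi,h\rangle
\]
and use $\EX\|J\Gamma^*\phi\|^2\le C\rho$ and $\EX\|h\|^2\prec1$.
\end{proof}

\section{Concentration and the ladder equation}

For a function $F$ of the configuration, put $\partial_y^+F:=F(\Y\cup\{y\})-F(\Y)$.

\begin{lemma}\label{moments}
Let $\Y$ be a Poisson process of intensity $\rho$ on a measurable set $\mathcal U\subseteq\TO$, and let $F$ be bounded by a polynomial in $\#\Y$. For $p\ge2$,
\[
\EX|F-\EX F|^p\le C_p\,\EX\Big(\rho\int_{\mathcal U}|\partial_y^+F|^2dy\Big)^{p/2}+C_p\,\rho\int_{\mathcal U}\EX|\partial_y^+F|^pdy\,.
\]
\end{lemma}

\begin{proof}
Give the points independent uniform labels $s\in[0,1]$, and let $\mathcal F_s$ be generated by the points with label less than $s$. By the Clark--Ocone formula \cite{LP1}, $F-\EX F$ is the compensated Poisson integral of $H(s,y):=\EX[\partial_y^+F\,|\,\mathcal F_s]$. By Kunita's inequality \cite[Theorem 4.4.23]{App}, its $p$-th moment is at most
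\[
C_p\,\EX\Big(\rho\iint|H|^2dy\,ds\Big)^{p/2}+C_p\,\rho\iint\EX|H|^pdy\,ds\,.
\]
Apply Jensen's inequality, first to the integral in $s$ and then to the conditional expectation.
\end{proof}

For $\im\fs>0$, let $g_\fs$ be the Fourier multiplier
\[
g_\fs:=(1-\rho\fs G)^{-1}G=\frac{\chi(D)}{|D|^2-k^2-\rho\fs\chi(D)}\,.
\]
The operator $g:=g_\ft$ is the resolvent of Foldy's effective medium.

\begin{lemma}\label{eff}
Let $\fs$ be deterministic, with $\im\fs>0$ and $|\fs|+1/\im\fs\prec1$. Then
\[
|\hat g_\fs(\xi)|\prec\frac1{\rho+||\xi|-\kappa|}\,,\qquad\|g_\fs\psi\|_\K\prec\|\psi\|_{\K'}\,,\qquad\sup_x|g_\fs(x)-G(x)|\prec\rho\,.
\]
\end{lemma}

\begin{proof}
The denominator equals $|\xi|^2-\kappa^2+O_\prec(\rho)$, and for $|\xi|\le2\kappa$ its modulus is at least $\rho\im\fs$. This gives the first two bounds. Let $k_\fs$ be the square root of $k^2+\rho\fs$ in the upper half-plane. The multipliers of $g_\fs-G$ and of $(-\Delta-k_\fs^2)^{-1}-R_0$ agree for $|\xi|\le2\kappa$, and both are $O_\prec(\rho|\xi|^{-4})$ elsewhere. As in \eqref{images}, the kernel of the latter operator is $(e^{ik_\fs|x|}-e^{ik|x|})/(4\pi|x|)+O(\rho^\infty)$. The fraction has modulus at most $|k_\fs-k|\prec\rho$.
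\end{proof}

\begin{lemma}\label{weak}
If $\psi$ is deterministic and $\|\psi\|_{\K'}\prec1$, then
\[
\|\EX\R\psi-g\psi\|_\K\prec\rho^{1/2}\,,\qquad\sup_x\,\EX|\R\psi(x)-g\psi(x)|^2\prec\rho\,.
\]
\end{lemma}

\begin{proof}
Let $v:=\R\psi$. By \eqref{add}, \eqref{key} and Lemma \ref{norms},
\begin{equation}\label{L4}
\rho\int_\TO|\partial_y^+v(x)|^2dy\le CK^2\rho\,\|v\|_4^2\,\|\R(x,\cdot)\|_4^2\prec\rho\,.
\end{equation}
Lemma \ref{moments} with $p=2$ gives $\Var v(x)\prec\rho$. In particular $\Var\R(y,y)\prec\rho$. Since $\zeta\mapsto(\Theta-\zeta)^{-1}$ has Lipschitz constant $CK^2$ on the closed upper half-plane, also $\Var\ft_y\prec\rho$.

Let $\fs$ be as in Lemma \ref{eff}, and suppose that $\EX|\ft_y-\fs|^2\prec\rho$. By \eqref{Mecke} and Lemma \ref{apriori}, the mean of $\sum_jq_j\delta_{y_j}$ has density $\rho\,\EX[\ft_yv(y)]$. So \eqref{FL} gives
\[
\EX v=G(\psi+\rho\fs\,\EX v+\rho\,\mathsf r)\,,\qquad\mathsf r(y):=\EX[(\ft_y-\fs)v(y)]\,,
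\]
that is, $\EX v=g_\fs(\psi+\rho\,\mathsf r)$. By the Cauchy--Schwarz inequality, $\|\mathsf r\|^2\prec\rho\,\EX\|v\|^2\prec1$. Thus $\|\rho\,\mathsf r\|_{\K'}\prec\rho^{1/2}$ and
\begin{equation}\label{means}
\|\EX\R\psi-g_\fs\psi\|_\K\prec\rho^{1/2}\,.
\end{equation}

First choose $\fs=\EX\ft_y$. It does not depend on $y$, by translation invariance, and it is admissible by \eqref{ty}. With $\psi=\delta_y$, \eqref{means} and Lemma \ref{eff} give $\EX\R(y,y)-G(0)\prec\rho^{1/2}$. By the variance bound and the identity in \eqref{ty}, $\EX|\ft_y-\ft|^2\prec\rho$. We may therefore use \eqref{means} again with $\fs=\ft$, and both assertions follow.
\end{proof}

A variance bound is not enough to replace $\ft_y$ by $\ft$ in expressions quadratic in the field, because the field could concentrate where the two differ. The next lemma excludes this.

\begin{lemma}\label{strong}
Let $\psi_y$, $y\in\TO$, be a measurable family of deterministic measures with $\|\psi_y\|_{\K'}\prec1$. Let $v,v'$ be random elements of $\K$, depending on $\Y$ in any way, with $\|v\|_\K+\|v'\|_\K\prec1$. Then
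\[
\rho\,\EX\int_\TO\Big(|\R\psi_y(y)-g\psi_y(y)|+|\ft_y-\ft|\Big)\,|v(y)v'(y)|\,dy\prec\rho^{1/5}\,.
\]
\end{lemma}

\begin{proof}
By \eqref{ty} and Lemma \ref{eff}, $\ft_y-\ft\prec|\R\delta_y(y)-g\delta_y(y)|+\rho$. Since $\rho\|v\|\|v'\|\prec1$, it suffices to treat $\Xi(y):=\R\psi_y(y)-g\psi_y(y)$. Note that $\Xi\prec1$. Put
\[
r:=\rho^{-1/4}\,,\qquad p:=360M\,,\qquad\text{so that}\quad L^{6/p}\le\rho^{-1/20}\,.
\]

Fix $y$ and let $\EX_y$ be the expectation conditioned on $\Y\cap B(y,r)=\varnothing$. This event has probability at least $\frac12$, and the conditioned process is Poisson on $\mathcal U:=\TO\setminus B(y,r)$. Let $\varphi:=\R(\cdot,y)$. By Lemma \ref{weak}, Lemma \ref{eff} and \eqref{kernels},
\[
|\EX_y\varphi(x)|\le|g(x-y)|+2\,\EX|\varphi(x)-g(x-y)|\prec\rho^{1/4}\,,\qquad x\in\mathcal U\,.
\]
Apply Lemma \ref{moments} to $\varphi(x)$, using \eqref{L4} for the first term and \eqref{add} for the second:
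\[
\EX_y|\varphi(x)|^p\prec\rho^{p/4}+\rho\,\EX_y\int_{\mathcal U}|\varphi(y')|^p\,|\R(x,y')|^p\,dy'\,,\qquad x\in\mathcal U\,.
\]
Integrate in $x$. Since $\|\R(\cdot,y')\|_p\prec1$, we get from \eqref{rule}
\[
\EX_y\|\varphi\|_{L^p(\mathcal U)}^p\prec L^3\rho^{p/4}+\rho\,\EX_y\|\varphi\|_{L^p(\mathcal U)}^p\,.
\]
The last term can be absorbed on the left, so $\EX_y\|\varphi\|_{L^p(\mathcal U)}^p\prec L^3\rho^{p/4}$.

Next, $\partial_{y'}^+\Xi(y)=\ft_{y'}\,\R\psi_y(y')\,\varphi(y')\prec|\varphi(y')|$, and $\EX_y\Xi(y)\prec\rho^{1/2}$ by Lemma \ref{weak}. Lemma \ref{moments} and \eqref{L4} now give
\begin{equation}\label{highp}
\EX_y|\Xi(y)|^p\prec\rho^{p/2}+\rho\,\EX_y\|\varphi\|_{L^p(\mathcal U)}^p\prec L^3\rho^{p/4}\,.
\end{equation}

Let $\mathcal B:=\bigcup_jB(y_j,r)$. By Lemma \ref{traces} applied to the translates of $v$,
\[
\int_{\mathcal B}|v|^2\le\int_{|x|<r}\sum_j|v(y_j+x)|^2dx\prec r^3\,,
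\]
and likewise for $v'$. Hence $\rho\int_{\mathcal B}|\Xi vv'|\prec\rho r^3=\rho^{1/4}$. On the complement, with $1/p+1/p'=1$, Lemma \ref{norms} gives
\[
\rho\int_{\TO\setminus\mathcal B}|\Xi vv'|\le\rho\,\|\Xi\|_{L^p(\TO\setminus\mathcal B)}\|v\|_{2p'}\|v'\|_{2p'}\prec\|\Xi\|_{L^p(\TO\setminus\mathcal B)}\,.
\]
The condition $y\notin\mathcal B$ is the event on which we conditioned. By \eqref{highp},
\[
\EX\|\Xi\|_{L^p(\TO\setminus\mathcal B)}\le\Big(\int_\TO\EX_y|\Xi(y)|^pdy\Big)^{1/p}\prec L^{6/p}\rho^{1/4}\le\rho^{1/5}\,.\qedhere
\]
\end{proof}

We now take two points $z_1,z_2\in\mathcal D$ and mark the corresponding objects by the indices $1$ and $2$; in particular $v_i:=\R_i\phi$. For a deterministic operator $A$ on $L^2(\TO)$ with $\|A\|\le C$, put
\[
\Q(A):=\rho\,\langle v_2,Av_1\rangle\,,\qquad A^\flat(y):=\rho\,\langle g_2\delta_y,Ag_1\delta_y\rangle\,.
\]
Both are $O_\prec(1)$. We regard $A^\flat$ as a multiplication operator.

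\begin{theorem}\label{ladder}
One has $\Var\Q(A)\prec\rho$ and
\begin{equation}\label{BS}
\EX\Q(A)=\rho\,\langle g_2\phi,Ag_1\phi\rangle+\ft_1\bar\ft_2\,\EX\Q(A^\flat)+O_\prec(\rho^{1/5})\,.
\end{equation}
\end{theorem}

\begin{proof}
By \eqref{add} and the symmetry of the kernels,
\begin{align*}
\partial_y^+\Q(A)={}&\ft_{1,y}\,v_1(y)\,\R_1\big(\rho\,\overline{A^*v_2}\big)(y)+\overline{\ft_{2,y}\,v_2(y)\,\R_2\big(\rho\,\overline{Av_1}\big)(y)}\\
&+\ft_{1,y}\,v_1(y)\,\overline{\ft_{2,y}\,v_2(y)}\ \rho\,\langle\R_2\delta_y,A\R_1\delta_y\rangle\,.
\end{align*}
The sources $\rho\,\overline{A^*v_2}$ and $\rho\,\overline{Av_1}$ have norm $O_\prec(1)$ in $\K'$, and \eqref{key} applies to random sources too. Also $\rho\langle\R_2\delta_y,A\R_1\delta_y\rangle\prec1$. So each term is, up to a factor $O_\prec(1)$, a product of two functions of $y$ with $L^4$ norm $O_\prec(1)$. Lemma \ref{moments} gives the variance bound.

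To compute the mean, rewrite \eqref{FL} as
\[
v_1=g_1\phi+g_1\Big(\sum_jq_{1,j}\delta_{y_j}-\rho\,\ft_1v_1\Big)\,.
\]
Let $\Psi(y):=\rho\langle v_2,Ag_1\delta_y\rangle=g_1(\rho\,\overline{A^*v_2})(y)$. Then $\|\Psi\|_\K\prec1$ and
\[
\Q(A)=\rho\,\langle v_2,Ag_1\phi\rangle+\sum_jq_{1,j}\Psi(y_j)-\rho\,\ft_1\int_\TO v_1\Psi\,.
\]
Put $\psi_y:=\rho\,\overline{Ag_1\delta_y}$, which is deterministic and has norm $O_\prec(1)$ in $\K'$. When the point $y$ is added, its charge is $\ft_{1,y}v_1(y)$, and by \eqref{add} the number $\Psi(y)$ increases by $\overline{\ft_{2,y}v_2(y)\R_2\psi_y(y)}$. Therefore \eqref{Mecke} gives the exact identity
\begin{align*}
\EX\Q(A)={}&\rho\,\langle\EX v_2,Ag_1\phi\rangle+\rho\,\EX\int_\TO(\ft_{1,y}-\ft_1)\,v_1(y)\Psi(y)\,dy\\
&+\rho\,\EX\int_\TO\ft_{1,y}\,\overline{\ft_{2,y}}\ \overline{\R_2\psi_y(y)}\ v_1(y)\overline{v_2(y)}\,dy\,.
\end{align*}
In the first term, Lemma \ref{weak} replaces $\EX v_2$ by $g_2\phi$ with an error $O_\prec(\rho^{1/2})$. The second term is $O_\prec(\rho^{1/5})$ by Lemma \ref{strong}. In the third, the same lemma replaces in turn $\ft_{1,y}$ by $\ft_1$, $\ft_{2,y}$ by $\ft_2$, and $\R_2\psi_y(y)$ by $g_2\psi_y(y)=\overline{A^\flat(y)}$, since all these factors are $O_\prec(1)$.
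\end{proof}

\section{The kinetic equation and the wave dynamics}

For $z_1,z_2$ in the upper half-plane, put $m_i:=m(z_i)$ and
\[
s:=-i(z_1-\bar z_2)\,,\quad\fc:=2\beta m_1\bar m_2\,,\quad\fd:=\mu s+\beta(m_1+\bar m_2)\,,\quad\fn:=\mu+\tau\fc\,.
\]
Since $\M e^{-izT}=m(z)e^{-izT}$, the stationary form of \eqref{RTE} is
\begin{equation}\label{weq}
(\fd+iP\cdot\theta)\,w=\fc\av w+S\,,\qquad w=w(z_1,z_2,P,\theta)\,.
\end{equation}

\begin{lemma}\label{wlem}
For every $\mu\ge0$, equation \eqref{weq} has a unique solution in $C({\mathbb S}^2)$. It satisfies
\begin{equation}\label{wbound}
|w|+|\nabla_Pw|^{1/2}\le C\,\frac{(1+|z_1|)^2}{\im z_1}
\end{equation}
and
\begin{equation}\label{cons}
s\,\fn\av w+i\av{P\cdot\theta\,w}=\av S\,.
\end{equation}
\end{lemma}

\begin{proof}
From $\re m=|m|^2(1+\im z/\gamma)$ and $\re s>0$ we get
\begin{equation}\label{gap}
\re\fd\ge\beta(|m_1|^2+|m_2|^2)\,,\qquad\re\fd-|\fc|\ge\frac\beta\gamma\,|m_1|^2\im z_1\,.
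\end{equation}
So $w\mapsto(\fd+iP\cdot\theta)w-\fc\av w$ is invertible by a Neumann series, and its inverse has norm at most $(\re\fd-|\fc|)^{-1}$. Applying this to \eqref{weq} and to its derivative in $P$ gives \eqref{wbound}. Next, $1/m_1+1/\bar m_2=2+s/\gamma$, so that $\fd-\fc=s\,\fn$. Averaging \eqref{weq} gives \eqref{cons}.
\end{proof}

The solution of \eqref{RTE} is
\begin{equation}\label{What}
\widehat W(T_1,T_2,P,\theta)=\frac1{4\pi^2}\iint e^{-iz_1T_1+i\bar z_2T_2}\,\tilde f(z_1)\overline{\tilde f(z_2)}\,w\,d\nu_1d\nu_2\,,
\end{equation}
where $z_i=\nu_i+i\sigma_i$ and $\sigma_i>0$. Indeed, $w$ is holomorphic in $(z_1,\bar z_2)$ and $\tilde f$ decreases rapidly in the closed upper half-plane. So the integral is smooth in $(T_1,T_2)$, solves the equation, and does not depend on $\sigma_1,\sigma_2$. Letting $\sigma_i\to\infty$ shows that it vanishes for $T_i\le0$. By Lemma \ref{wlem} it is the only such solution of at most exponential growth. From \eqref{Ekin} and \eqref{cons},
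\begin{equation}\label{dE}
\partial_T\mathcal E(T,P)=\av S|f(T)|^2-i\av{P\cdot\theta\,\widehat W(T,T,P,\theta)}\,,\qquad\mathcal E(0,P)=0\,.
\end{equation}

\begin{theorem}\label{freq}
Let $z,z_1,z_2\in\mathcal D$, $|P|\le2K$ and $\rho P\in\TO^*$. Let $a$ be a fixed Lipschitz function on $\RE^3$ and $A:=e^{-i\rho P\cdot x}a(D)$. Then
\begin{equation}\label{freq1}
\EX\big|\rho\kappa^2\langle u_{z_2},Au_{z_1}\rangle-\av{a(\kappa\theta)w}\big|\prec\rho^{1/5}\,.
\end{equation}
Moreover
\begin{equation}\label{freq2}
\EX\|u_z\|_{H^{1/2}}^2\prec\rho^{-1}\,,\qquad\EX|\langle\phi,u_z\rangle-\Sigma|\prec\rho^{1/2}\,,
\end{equation}
where $\Sigma$ is a constant with $\kappa\im\Sigma=\av S$.
\end{theorem}

\begin{proof}
Take $\Sigma:=\iint\overline{\phi(x)}\phi(x')\frac{e^{i\kappa|x-x'|}}{4\pi|x-x'|}\,dx\,dx'$. The value of $\im\Sigma$ follows from $\sin(\kappa|x|)/(\kappa|x|)=\av{e^{i\kappa\theta\cdot x}}$. By Lemmas \ref{weak} and \ref{eff}, $\EX|\langle\phi,v_z-G\phi\rangle|\prec\rho^{1/2}$, and by \eqref{images}, $\langle\phi,R_0\phi\rangle-\Sigma\prec\ve$. So \eqref{freq2} follows from Theorem \ref{reduction}.

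The form $\langle\cdot,A\,\cdot\rangle$ is bounded on $H^{1/2}$. By Theorem \ref{reduction},
\[
\EX|\rho\langle u_{z_2},Au_{z_1}\rangle-\Q(A)|\prec\rho^{1/2}\,.
\]
Only the restriction of $A$ to $\K$ enters $\Q(A)$ and \eqref{BS}, and this restriction is bounded in $L^2$. So Theorem \ref{ladder} applies, and it remains to compute $\EX\Q(A)$. Put
\[
I(a):=\frac\rho{L^3}\sum_{\xi\in\TO^*}\overline{\hat g_2(\xi-\rho P)}\,a(\xi)\,\hat g_1(\xi)\,.
\]
Then
\begin{equation}\label{flat}
A^\flat(y)=e^{-i\rho P\cdot y}I(a)\,,\qquad\rho\,\langle g_2\phi,Ag_1\phi\rangle=I\big(a\,\hat\phi\,\overline{\hat\phi(\cdot-\rho P)}\big)\,.
\end{equation}
The function being summed in $I(a)$ is supported in $|\xi|\le3\kappa$ and has Lipschitz constant $O_\prec(\rho^{-3})$. We may therefore replace $L^{-3}\sum$ by $(2\pi)^{-3}\int d\xi$, with an error $O_\prec(\rho^{-2}/L)=O_\prec(\rho)$. Write $\xi=(\kappa+\rho\varsigma)\theta$. By Lemma \ref{eff}, the region $|\varsigma|\ge\rho^{-1/2}$ contributes $O_\prec(\rho^{1/2})$. Let $\zeta_i:=\mu z_i+i\beta m_i$, so that $|\zeta_i|+1/\im\zeta_i\prec1$. For $|\varsigma|\le\rho^{-1/2}$,
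\[
\hat g_1(\xi)=\frac{1+O_\prec(\rho^{1/2})}{2\kappa\rho\,(\varsigma-\zeta_1)}\,,\qquad
\hat g_2(\xi-\rho P)=\frac{1+O_\prec(\rho^{1/2})}{2\kappa\rho\,(\varsigma-P\cdot\theta-\zeta_2)}\,.
\]
Hence, up to $O_\prec(\rho^{1/2})$,
\[
I(a)=\frac1{8\pi^2}\av{\int_\RE\frac{a(\kappa\theta)\,d\varsigma}{(\varsigma-\zeta_1)(\varsigma-P\cdot\theta-\bar\zeta_2)}}
=\frac1{4\pi}\av{\frac{a(\kappa\theta)}{\fd+iP\cdot\theta}}\,,
\]
by the residue theorem and $-i(\zeta_1-\bar\zeta_2)=\fd$. The error depends on $a$ only through its Lipschitz norm on $|\xi|\le3\kappa$, so the formula applies to both symbols in \eqref{flat}.

Let $w_*:=\kappa^2\,\EX\Q(e^{-i\rho P\cdot x})$. Since $\ft_1\bar\ft_2=4\pi\fc$, equation \eqref{BS} becomes
\begin{equation}\label{closed}
\kappa^2\,\EX\Q(A)=\av{a(\kappa\theta)\,\frac{S+\fc\,w_*}{\fd+iP\cdot\theta}}+O_\prec(\rho^{1/5})\,.
\end{equation}
For $a=1$ this is an equation for $w_*$, which $\av w$ solves without the error term. By \eqref{gap},
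\[
\Big|1-\fc\av{(\fd+iP\cdot\theta)^{-1}}\Big|^{-1}\le\frac{\re\fd}{\re\fd-|\fc|}\prec1\,.
\]
So $w_*-\av w\prec\rho^{1/5}$. Inserting this in \eqref{closed} and using \eqref{weq} gives \eqref{freq1}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{S41}\hfill

Let $u$ first be the solution of $(1+V)\partial_t^2u-\Delta u=\mathsf F$ on $\TO$ which vanishes for $t\le0$, and let $|P|\le2K$, $\rho P\in\TO^*$. By Laplace inversion,
\begin{equation}\label{inv}
u(T/\ve)=\frac{\ve^{1/2}e^{-i\kappa T/\ve}}{2\pi}\int_\RE e^{-izT}\tilde f(z)\,u_z\,d\nu\,,\qquad z=\nu+i/K\,.
\end{equation}
For $0\le T\le K$ we have $|e^{-izT}|\le e$. By \eqref{trivial} and the rapid decrease of $\tilde f$, the part $|\nu|>K/2$ of the integral is $O(\rho^\infty)$ in $H^1$, together with its time derivative. By \eqref{wbound}, the corresponding part of \eqref{What}, with $\sigma_i=1/K$, is $O(\rho^\infty)$ too. On the rest of the line, $z\in\mathcal D$.

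Insert \eqref{inv} in the left side of \eqref{main1} and compare with \eqref{What}. As $\ve/\mu=\rho$, the supremum of that left side over $T_1,T_2\in[0,K]$ is at most
\[
C\iint_{|\nu_1|,|\nu_2|\le K/2}|\tilde f(z_1)\tilde f(z_2)|\,\big|\rho\kappa^2\langle u_{z_2},Au_{z_1}\rangle-\av{a(\kappa\theta)w}\big|\,d\nu_1d\nu_2+O(\rho^\infty)\,.
\]
By \eqref{freq1}, its expectation is $O_\prec(\rho^{1/5})$. This holds for every Lipschitz $a$, in particular for the coordinates of $\xi$. In the same way \eqref{freq2} gives, with suprema over $t=T/\ve$, $0\le T\le K$,
\begin{gather}
\EX\sup\|u\|_{H^{1/2}}^2\prec\mu\,,\qquad\EX\sup\|\partial_tu+i\kappa u\|_{H^{1/2}}^2\prec\ve^2\mu\,,\label{t1}\\
\EX\sup\big|\ve^{-1/2}e^{i\kappa t}\langle\phi,u\rangle-\Sigma f(T)\big|\prec\rho^{1/2}\,.\label{t2}
\end{gather}

We turn to the energy. The identity $\partial_tE=\operatorname{div}\re(\partial_t\bar u\,\nabla u)+\re(\partial_t\bar u\,\mathsf F)$ gives
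\begin{equation}\label{balance}
\begin{split}
\partial_T\int e^{-i\rho P\cdot x}E(T/\ve,x)\,dx={}&\frac i\mu\,P\cdot\int e^{-i\rho P\cdot x}\re(\partial_t\bar u\,\nabla u)\,dx\\
&+\frac1\ve\int e^{-i\rho P\cdot x}\re(\partial_t\bar u\,\mathsf F)\,dx\,.
\end{split}
\end{equation}
In the rest of this paragraph, errors are measured by the expectation of their supremum in $T$. By \eqref{t1}, replacing $\partial_tu$ by $-i\kappa u$ on the right costs $O_\prec(\rho^{1/2})$. The first term becomes
\[
-\frac{i\kappa}\mu\,P\cdot\big\langle u,\,e^{-i\rho P\cdot x}(D-\rho P/2)u\big\rangle\,.
\]
By \eqref{t1} and the estimate just proved for $a(\xi)=\xi$, this is $-i\av{P\cdot\theta\,\widehat W(T,T,P,\theta)}$ up to $O_\prec(\rho^{1/5})$. In the second term, $\phi$ has compact support, so replacing $e^{-i\rho P\cdot x}$ by $1$ costs $O_\prec(\ve^{-1/2}\rho\,\mu^{1/2})=O_\prec(\rho^{1/2})$. By \eqref{t2}, what remains is $\kappa\im\Sigma\,|f(T)|^2=\av S|f(T)|^2$, up to $O_\prec(\rho^{1/2})$. Integrating \eqref{balance} in $T$ and using \eqref{dE}, we find that the supremum of the left side of \eqref{main2} also has expectation $O_\prec(\rho^{1/5})$.

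It remains to return to $\RE^3$. Realize the process on $\TO$ as the restriction of the original one to $[-L/2,L/2)^3$. In both problems the speed of propagation is at most $1$, so up to the time $K/\ve$ both solutions are supported in $B(0,2K/\ve)$. They coincide unless two bodies meeting this ball overlap. By \eqref{Mecke}, this has probability at most
\[
C\,(K/\ve)^3\rho^2\ve^3=CK^3\rho^2\,.
\]
If $a\in C_c^\infty(\RE^3)$, the kernel of $a(D)$ is a Schwartz function, so replacing the periodic operator by the Euclidean one changes \eqref{main1} by $O(\rho^\infty)$. Given any $|P|\le K$, choose $P'$ with $\rho P'\in\TO^*$ and $\rho|P-P'|\le C/L$. On the support of $u$ we have $|e^{-i\rho P\cdot x}-e^{-i\rho P'\cdot x}|\le CK\ve^2$. By \eqref{t1}, \eqref{wbound} and the energy estimate for $P=0$, passing from $P'$ to $P$ costs $O_\prec(\ve^2)$ in expectation.

Now fix $\delta$ so small that all the bounds $O_\prec(\rho^{1/5})$, and $K^3\rho^2$, are at most $C\rho^{1/6}$. Markov's inequality completes the proof.\qed

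\subsection{Proof of Theorem \ref{diff}}\hfill

Fix $P$ and put $P_T:=P/\sqrt T$. We first show that
\begin{equation}\label{limE}
\mathcal E(T,P_T)\longrightarrow\frac{\av S}{2\pi}\int_\RE|\tilde f(\nu)|^2e^{-\mathsf D(\nu)|P|^2}d\nu\,.
\end{equation}
In \eqref{What} take $\sigma_1=\sigma_2=1/T$, $\nu_2=\nu$ and $\nu_1=\nu+y/T$, so that $s=(2-iy)/T$. Integrating \eqref{dE} from $-\infty$ to $T$ gives, for large $T$,
\begin{equation}\label{Eint}
\mathcal E(T,P_T)=\av S\|f\|^2-\frac1{4\pi^2}\iint\frac{e^{2-iy}}{2-iy}\,\tilde f(z_1)\overline{\tilde f(z_2)}\ i\av{P_T\cdot\theta\,w}\,dy\,d\nu\,,
\end{equation}
where $w=w(z_1,z_2,P_T,\theta)$. By \eqref{weq} and the symmetry $\theta\mapsto-\theta$,
\begin{gather*}
i\av{P_T\cdot\theta\,w}=\fc B\av w+B'\,,\\
B:=\av{\frac{(P_T\cdot\theta)^2}{\fd^2+(P_T\cdot\theta)^2}}\,,\qquad B':=\av{\frac{iP_T\cdot\theta\,S}{\fd+iP_T\cdot\theta}}\,.
\end{gather*}
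Thus \eqref{cons} reads
\begin{equation}\label{pole}
(s\,\fn+\fc B)\av w=\av S-B'\,.
\end{equation}

Let $\varpi:=1+|\nu_1|+|\nu_2|$. By \eqref{gap}, $\re\fd\ge c\varpi^{-2}$, whence
\[
|B|\le C\varpi^4/T\,,\qquad|B'|\le C\varpi^2/\sqrt T\,.
\]
Since $\re(1/\bar m_2)>0$, we also have, uniformly in $\mu\ge0$,
\[
|\fn|=|m_2|\,\big|\mu/\bar m_2+2\beta\tau m_1\big|\ge2\beta\tau\,|m_2|\re m_1\ge c\varpi^{-3}\,.
\]
By \eqref{wbound}, $|w|\le CT\varpi^2$. Then \eqref{pole} gives $|s\,\fn\av w|\le C\varpi^6$, and consequently
\begin{equation}\label{dom}
|\fc B\av w|\le\frac{C\varpi^{13}}{T|s|}=\frac{C\varpi^{13}}{|2-iy|}\,.
\end{equation}
The factor $\tilde f(z_1)\overline{\tilde f(z_2)}$ decreases faster than any power of $\varpi$. Hence $B'$ contributes $O(T^{-1/2}\log T)$ to \eqref{Eint}, and by \eqref{dom} dominated convergence applies to the term $\fc B\av w$.

For fixed $\nu$ and $y$, both $\fc$ and $\fd$ tend to $2\beta|m(\nu)|^2=1/\ell(\nu)$. Therefore $\fn\to\mu_0+\tau/\ell(\nu)$ and $T\fc B\to\ell(\nu)|P|^2/3$. By \eqref{pole},
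\[
\fc B\av w\longrightarrow\av S\,\frac{\mathsf D(\nu)|P|^2}{2-iy+\mathsf D(\nu)|P|^2}\,.
\]
For $x\ge0$, Laplace inversion gives
\[
\frac1{2\pi}\int_\RE\frac{e^{2-iy}\,x\,dy}{(2-iy)(2-iy+x)}=1-e^{-x}\,.
\]
Together with $\|f\|^2=\frac1{2\pi}\int|\tilde f(\nu)|^2d\nu$, this proves \eqref{limE}.

Let $\mathfrak m$ be the image of the measure $E(T/\ve,x)\,dx$ under $x\mapsto\rho x/\sqrt T$. By \eqref{main2} and \eqref{limE}, for every $P$ the Fourier transform $\hat{\mathfrak m}(P)$ converges in probability to that of the Gaussian mixture in the statement. In particular the total mass $\hat{\mathfrak m}(0)$ converges. Since $|\hat{\mathfrak m}(P)|\le\hat{\mathfrak m}(0)$, dominated convergence on the event $\hat{\mathfrak m}(0)\le\av S\|f\|^2+1$ proves the assertion for Schwartz functions $\Phi$. The measures are non-negative and their masses converge to the mass of the limit, so the assertion extends to every bounded continuous $\Phi$.\qed

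\end{document}
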